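# Equilibrium states, limit theorems and specification for geodesic flows on rank one CAT(0) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Constantine, Lafont and Thompson proved weak specification, and uniqueness of equilibrium states for Hölder potentials, for geodesic flows on compact locally CAT(−1) spaces. We extend both results to compact rank one locally CAT(0) spaces. We define a singular set for such a space and show that every Hölder potential with a pressure gap has a unique equilibrium state. This measure is a suspension of a Gibbs measure on a countable full shift, with exponential tails. Analyticity of the pressure, a central limit theorem, local large deviations and equidistribution of closed geodesics follow.

## 1. Introduction

Let $X$ be a compact, connected, locally CAT(0) geodesic space, with universal cover $Y$ and deck group $\Gamma$. We assume throughout that $X$ has **rank one**: $\Gamma$ is not cyclic, and some element of $\Gamma$ has an axis that bounds no flat half-plane. Geodesic completeness is not assumed.

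Let $GY$ be the space of isometric embeddings $\mathbb R\to Y$, with metric
$$d(u,w)=\int_{\mathbb R} d(u(t),w(t))\,e^{-2|t|}\,dt .$$
The geodesic flow $g_t$ acts on $GY$ and on $GX=GY/\Gamma$. The endpoints of $u\in GY$ are $u^\pm\in\partial Y$. We write $P(\varphi)$ for topological pressure and $P(Z,\varphi)$ for the pressure on a compact invariant set $Z$, with $P(\emptyset,\varphi)=-\infty$.

### Previous results

* **CAT(−1) spaces.** The paper [CLT1] proves weak specification, uniqueness and the Gibbs property for Hölder potentials, equidistribution, entropy density and large deviations. A Markov coding and the resulting limit theorems came in [CLT2]; see also [DT2]. Noncompact spaces are treated in [DT1, CTW].
* **Rank one CAT(0) spaces.** Ricks [R] proved uniqueness for the potential $\varphi=0$ when $X$ is geodesically complete.
* **Rank one manifolds.** Burns, Climenhaga, Fisher and Thompson [BCFT] proved uniqueness and equidistribution under a pressure gap. These measures are Bernoulli [ALP]. For surfaces, the pressure function of the geometric potential is $C^1$ on $(-\infty,1)$ [BCFT]. Thompson and Wang [TW] proved a central limit theorem for certain sequences of measures that approximate the measure of maximal entropy.
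* **Flat cone surfaces.** Call, Constantine, Erchenko, Sawyer and Work [C+] proved uniqueness under a pressure gap.

### New results

Call $u,w\in GY$ a *stable pair* if $u^+=w^+$ and $u(0),w(0)$ lie on the same horosphere centred at that point. Define *unstable pairs* using $u^-=w^-$.

**Definition.** A geodesic $v$ is **regular** if there are an open neighbourhood $U$ of $v$ and $T\ge1$ such that
$$d(u(-T),w(-T))\ge 2\,d(u(0),w(0))$$
for all stable pairs in $U$, and the same holds with $+T$ in place of $-T$ for all unstable pairs in $U$. Let $\mathrm{Reg}\subset GX$ be the image of the regular geodesics, and let $\mathrm{Sing}$ be its complement.

The set $\mathrm{Sing}$ is compact and invariant. It is empty for CAT(−1) spaces, it is the usual singular set for manifolds, and it is contained in the singular set of [C+] for flat cone surfaces (Section 8).

A *closed geodesic* $c$ is a periodic orbit together with a period $\ell(c)$, not necessarily the least one. We write $\varphi(c)$ for the integral of $\varphi$ over that period and $\mu_c$ for the invariant probability on the orbit.

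**Theorem A.** *Let $\varphi:GX\to\mathbb R$ be Hölder, with $P(\mathrm{Sing},\varphi)<P(\varphi)$.*

1. *There is a unique equilibrium state $\mu$. It satisfies $\mu(\mathrm{Reg})=1$ and $\operatorname{supp}\mu=\overline{\mathrm{Reg}}$.*
2. *$(GX,g_t,\mu)$ is isomorphic to a suspension flow over a two-sided full shift on a countable alphabet. The base measure $\nu$ is the Gibbs measure of a locally Hölder potential. The roof $r$ is locally Hölder, and $\int e^{cr}d\nu<\infty$ for some $c>0$.*
3. *For all large $L$, the normalized sum $\sum e^{\varphi(c)}\mu_c$ over regular closed geodesics with $t-L<\ell(c)\le t$ converges to $\mu$ as $t\to\infty$.*

*Moreover, let $\psi$ be Hölder. Put $P_s=P(\varphi+s\psi)$ and $\psi_t=\int_0^t\psi\circ g_u\,du$.*

4. *The function $s\mapsto P_s$ is real analytic near $0$.*
5. *Under $\mu$, $t^{-1/2}(\psi_t-t\int\psi\,d\mu)$ converges in law to a centred Gaussian of variance $P_0''$. The variance vanishes if and only if $\psi(c)=\ell(c)\int\psi\,d\mu$ for every regular closed geodesic $c$.*
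6. *For small $|s|$, $\ t^{-1}\log\int e^{s\psi_t}d\mu\to P_s-P_0$. If $P_0''>0$, then for small $s>0$,*
$$t^{-1}\log\mu\{\psi_t\ge tP_s'\}\to P_s-P_0-sP_s' .$$

The gap is necessary for (1): if it fails, $\mathrm{Sing}$ carries an equilibrium state, by Lemma 4(a). The gap is also a $C^0$-open condition on $\varphi$.

**Theorem B.** *If $\mathrm{Reg}\neq\emptyset$ and $\varphi$ is continuous and locally constant near $\mathrm{Sing}$, then $P(\mathrm{Sing},\varphi)<P(\varphi)$. In particular, Theorem A then applies to all Hölder potentials of sufficiently small oscillation.*

Call a geodesic *strip-free* if it bounds no flat strip in $Y$.

**Theorem C.** *Let $Q\subset GX$ be a compact set of strip-free geodesics. The orbit segments with both endpoints in $Q$ have weak specification at every scale. That is, for each $\delta>0$, any finite list of them is $\delta$-shadowed, in order, by one orbit, with transition times bounded in terms of $Q$ and $\delta$. In particular, the whole flow has weak specification if $Y$ has no flat strips.*

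**Corollary D.** *On a closed rank one manifold, Theorem A also holds when $\varphi$ and $\psi$ are sums of a Hölder function and a multiple of the geometric potential $\varphi^u$. For a closed rank one surface, $q\mapsto P(q\varphi^u)$ is real analytic on $(-\infty,1)$.*

For CAT(−1) spaces, these results recover the specification, uniqueness and equidistribution theorems of [CLT1]. To my knowledge, Theorem A is the first uniqueness theorem for nonzero potentials on general rank one CAT(0) spaces. The exponential tails, analyticity and central limit theorem appear to be new even for rank one manifolds.

I do not prove that every rank one space has a regular geodesic, so Theorem A does not contain all of [R]. Entropy density cannot be extended, since it fails for surfaces with a flat cylinder [CS].

**Method.** We build an open rectangle all of whose returns are Markov, adapting the nice sets of complex dynamics [RL, PRL]. Its first return map may have unbounded distortion, because nearby orbits need not converge while they are close to $\mathrm{Sing}$. A second inducing, in the spirit of Pliss times, removes this problem. Exponential tails are then deduced from uniqueness. For shift spaces, Climenhaga [Cl] obtained towers from a pressure gap by a different method.

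Below, $C<\infty$ and $\theta\in(0,1)$ denote constants that may change from line to line.

## 2. Geometric preliminaries

The map $t\mapsto d(g_tu,g_tw)$ is convex, and
$$d(u(0),w(0))\le d(u,w),\qquad d(u,g_tu)=|t|,\qquad d(g_tu,g_tw)\le e^{2|t|}d(u,w).$$
The first inequality is Jensen's. Closed bounded subsets of $GY$ are compact. By the flat strip theorem, a strip-free geodesic is determined up to a time shift by its endpoints.

Let $b_\xi(x,y)=\lim_{z\to\xi}(d(x,z)-d(y,z))$ be the Busemann cocycle. Put $\iota=\inf\{d(y,\gamma y):y\in Y,\ \gamma\ne1\}>0$. Given a base point $o$, put $|\gamma|=d(o,\gamma o)$. We use two known facts.

**(G1)** Let $V$ be a neighbourhood of a strip-free geodesic $u$. There are open neighbourhoods $N^\pm\subset Y\cup\partial Y$ of $u^\pm$ such that every point of $N^-$ is joined to every point of $N^+$ by a geodesic. Every such geodesic passes within $1$ of $u(0)$ and, if bi-infinite, has a parametrization in $V$. (This is [B, Lemma III.3.1], applied with small widths.)

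**(G2)** $\Gamma$ acts minimally on $\partial Y$ [H, Theorem 1.1].

**Lemma 1.** *The regular geodesics are strip-free and form an open invariant set. If $U,T$ are as in the definition and $u,w\in U$ is a stable pair, then*
$$d(u,w)\le (6T/t)\,d(g_{-t}u,g_{-t}w)\qquad(t>0).$$
*The time-reversed statement holds for unstable pairs.*

*Proof.* Openness and $\Gamma$-invariance are clear. A geodesic bounding a flat strip forms stable pairs, at constant positive distance, with geodesics arbitrarily close to it. So it is not regular.

For a stable pair in $U$, the functions $\rho(t)=d(u(t),w(t))$ and $D(t)=d(g_tu,g_tw)$ are convex and nonincreasing. Given $s$, put $a=\max(T,|s|)$. Then $\rho(-a)\ge2\rho(0)$, so convexity gives
$$\rho(s-4a)\ge\rho(-3a)\ge2\rho(-a)\ge2\rho(s).$$
Unstable pairs are symmetric. Hence $g_sU$ consists of regular geodesics.

Splitting the integral that defines $D(T)$ at time $0$ gives
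$$D(T)\le\rho(0)+e^{-2T}D(0)\le\tfrac23D(-T).$$
So $D$ has slope at most $-D(-T)/(6T)$ on $(-\infty,-T]$. Together with monotonicity, this gives $D(-t)\ge tD(0)/(6T)$. ∎

**Lemma 2.** *Suppose $w_n\to w$, $t_n\to\infty$, $z_n^-=w_n^-$, and $d(z_n(0),w_n(t_n))$ is bounded. Then $z_n^+\to w^+$. The time-reversed statement also holds.*

*Proof.* The function $t\mapsto d(z_n(t-t_n),w_n(t))$ is nondecreasing, hence uniformly bounded for $t\le t_n$. So every limit point of $g_{-t_n}z_n$ is parallel to $w$. ∎

**Lemma 3.** *Let $V,V'$ be neighbourhoods of strip-free geodesics $u,u'$, and let $T_0>0$. There is a finite set $\Delta\subset\Gamma$ such that, for all but finitely many $\gamma\in\Gamma$, there are $f,f'\in\Delta$, $w\in V$ and $t\ge T_0$ with $g_tw\in f\gamma f'V'$.*

*Proof.* We may assume that $V,V'$ are bounded. Take $N^\pm,N'^\pm$ from (G1). If the lemma fails, there are distinct $\gamma_n$ for which it fails with $\Delta=\Delta_n$, where $\Delta_n\uparrow\Gamma$. Pass to a subsequence with $\gamma_n^{\pm1}o\to\zeta^\pm\in\partial Y$. By (G2), choose $f,f'$ with $f\zeta^+\in N^+$ and $f'^{-1}\zeta^-\in N'^-$. Then $\alpha_n=f\gamma_nf'$ satisfies $\alpha_no\to f\zeta^+$ and $\alpha_n^{-1}o\to f'^{-1}\zeta^-$.

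For large $n$, the ray from $\alpha_n^{-1}o$ to $u'^+$ passes within $1$ of $u'(0)$. Thus the ray from $o$ to $\alpha_nu'^+$ passes boundedly close to $\alpha_no$, and so $\alpha_nu'^+\to f\zeta^+$. Similarly $\alpha_n^{-1}u^-\to f'^{-1}\zeta^-$.

By (G1), some $w_n\in V$ joins $u^-$ to $\alpha_nu'^+$, and $g_{t_n}w_n\in\alpha_nV'$ for some $t_n$. The positive ray of $w_n$ passes boundedly close to $\alpha_no$, so $t_n\to+\infty$. This contradicts the choice of $\gamma_n$. ∎

**Lemma 4.** *(a) Entropy is finite and upper semicontinuous on invariant probabilities.*

*(b) Let $\varphi$ be continuous. Let $\mathcal G_n$ be sets of regular closed geodesics with lengths in $(t_n-L,t_n]$, where $t_n\to\infty$, and put $Z_n=\sum_{c\in\mathcal G_n}e^{\varphi(c)}$. Then $\limsup t_n^{-1}\log Z_n\le P(\varphi)$. If $t_n^{-1}\log Z_n\to P(\varphi)$, then every limit point of $Z_n^{-1}\sum_{c\in\mathcal G_n}e^{\varphi(c)}\mu_c$ is an equilibrium state.*

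*Proof.* (a) As in [R], a small two-sided infinite Bowen ball lifts to a compact set of parallel geodesics. The flow preserves their mutual distances, so the ball has zero entropy. Thus $g_1$ is entropy-expansive [Bo], which implies (a).

(b) First let $L\le\iota/4$. Suppose parametrizations of $c,c'\in\mathcal G_n$ stay within $\iota/4$ in $X$ during $[0,t_n]$. Then so do suitable lifts $\tilde c,\tilde c'$. The deck transformations translating these lifts by $\ell(c)$ and $\ell(c')$ send $\tilde c(0)$ to points less than $\iota$ apart, so they coincide. The lifts are therefore parallel, and regularity gives $c=c'$.

So choosing one point on each $c$ gives a $(t_n,\iota/4)$-separated set. Both claims now follow from the proof of the variational principle [W, Theorem 9.10].

For general $L$, split the window into finitely many short ones. Pass to a subsequence along which their shares of $Z_n$ converge, and apply the first case to each window with positive limiting share. ∎

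## 3. Proof of Theorem C

Fix $\delta<1/100$. For a lift $q$ of a point of $Q$, (G1) gives compact neighbourhoods $A_q,B_q\subset\partial Y$ of $q^-,q^+$ such that each pair in $A_q\times B_q$ is joined, and every joining geodesic has a parametrization within $\delta$ of $q$. Choose an open set $V_q\ni q$ inside the $\delta$-ball about $q$, whose closure has endpoints in the interiors of $A_q$ and $B_q$. The images of finitely many of these sets, indexed by $i$, cover $Q$.

There is $T_0\ge1$ such that
$$u\in V_i,\quad g_tu\in\gamma V_j,\quad t\ge T_0\quad\Longrightarrow\quad\gamma B_j\subset B_i,\quad A_i\subset\gamma A_j .$$
For the first inclusion, take a sequence of counterexamples with $t\to\infty$, and apply Lemma 2 to geodesics from $u^-$ to points of $\gamma B_j\setminus B_i$. The second is symmetric. Call such a segment $(u,t)$ a *link* from $i$ to $j$.

Suppose $(u_k,t_k)$, $1\le k\le N$, are links from $i_{k-1}$ to $i_k$, with elements $\gamma_k$. Put $\alpha_k=\gamma_1\cdots\gamma_k$. The sets $\alpha_kA_{i_k}$ increase and the sets $\alpha_kB_{i_k}$ decrease. So for a geodesic $y$ from $A_{i_0}$ to $\alpha_NB_{i_N}$, there are times $s_k$ with $d(g_{s_k}y,\alpha_kq_{i_k})\le\delta$.

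Put $x_k=\alpha_kq_{i_k}(0)$. If a geodesic $z$ passes within $\delta$ of $x_{k-1}$ and $x_k$, its signed travel time is within $2\delta$ of both $b_{z^-}(x_k,x_{k-1})$ and $b_{z^+}(x_{k-1},x_k)$. Apply this to $y$, to $\alpha_{k-1}u_k$, and to a geodesic from $y^-$ to $\alpha_{k-1}u_k^+$. We obtain $|s_k-s_{k-1}-t_k|\le8\delta$. By convexity, $y$ shadows each link within $10\delta$.

Segments of length at least $T_0$ with endpoints in $Q$ lift to links. By Lemma 3 and compactness, there is a finite set of links whose initial parts $\delta$-shadow all shorter segments starting in $Q$. By Lemma 3, we can also fix one link from $i$ to $j$ for each pair $i,j$.

Given a list of segments, replace the short ones by links from the finite set, and insert a fixed link between consecutive segments. The resulting geodesic $y$ shadows the list within $11\delta$, with positive and uniformly bounded transition times. ∎

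## 4. An open Markov rectangle

Fix a regular $v$, with $U,T$ as in the definition, and put $o=v(0)$. Choose $\varepsilon\le\min(1,\iota)/200$ so that the $3\varepsilon$-ball about $v$ lies in $U$.

### A cross-section

The function $\beta(w)=b_{v^+}(o,w(0))$ is $1$-Lipschitz. If $d(w,v)<\varepsilon$, then $t\mapsto\beta(g_tw)$ is concave and differs from $t$ by at most $e^{2|t|}\varepsilon$. Comparing $t=1$ and $t=2$ shows that its slope is at least $1/2$ on $(-\infty,1]$. Put
$$S=\{w:\ d(w,v)<\varepsilon,\ \beta(w)=0\}.$$
For $u,u'\in S$ and $|s|\le1$ we get $|s|/2\le|\beta(g_su')|\le d(u,g_su')$. Hence
$$d(u,u')\le3\,d(u,g_su').\tag{4.1}$$

Every geodesic near a point of $S$ enters $S$ after a small time shift. Together with (G1), this shows that $w\mapsto(w^-,w^+)$ is a homeomorphism from $S$ onto an open subset of $\partial Y\times\partial Y$. Denote its inverse by $[\xi,\eta]$. Choose compact neighbourhoods $A_0$ of $v^-$ and $B_0$ of $v^+$ with $A_0\times B_0$ in this open set.

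Suppose $g_tw=\gamma w'$ with $w,w'\in S$. Then
$$|t-b_{w^+}(o,\gamma o)|,\quad|t-b_{w^-}(\gamma o,o)|,\quad\big||t|-|\gamma|\big|\ \le\ 2\varepsilon.\tag{4.2}$$
Either $\gamma=1$ and $t=0$, or $\gamma\ne1$ and $|t|\ge0.99\,\iota$.

For $A\subset A_0$ and $B\subset B_0$, call $\gamma$ a **return** of $A\times B$ if $g_tw=\gamma w'$ for some $w,w'\in[A,B]$ and $t>0$. Let $\mathcal C$ be the set of returns $\gamma$ of $A_0\times B_0$ with $\gamma B_0\subset B_0$ and $\gamma^{-1}A_0\subset A_0$. For $\gamma\in\mathcal C$ and all $(\xi,\eta)\in A_0\times B_0$,
$$g_t[\xi,\gamma\eta]=\gamma[\gamma^{-1}\xi,\eta]\quad\text{for some }t>0.\tag{4.3}$$
Indeed, the two geodesics have the same endpoints, and by (4.2) the sign of $t$ depends on neither $\xi$ nor $\eta$. It follows that $\mathcal C$ is a semigroup.

If $v$ projects to a periodic orbit, let $\gamma_v$ generate the group of deck translations along $v$, in the positive direction. By Lemma 2, $\gamma_v^kB_0\subset B_0$ and $\gamma_v^{-k}A_0\subset A_0$ for large $k$. Replace $B_0$ by $\bigcap_{k\ge0}\gamma_v^{-k}B_0$ and $A_0$ by $\bigcap_{k\ge0}\gamma_v^kA_0$. These intersections reduce to finite ones, so they are still neighbourhoods. We may thus assume that $\gamma_v\in\mathcal C$.

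### Contracting metrics

Put $d_A^0(\xi,\xi')=\max_{\eta\in B_0}d([\xi,\eta],[\xi',\eta])$. This metric induces the topology of $A_0$. We claim that $\gamma^{-1}$ is $C/|\gamma|$-Lipschitz for $d_A^0$ when $\gamma\in\mathcal C$.

To see this, let
$$u=[\xi,\gamma\eta],\quad u'=[\xi',\gamma\eta],\quad z=[\gamma^{-1}\xi,\eta],\quad z'=[\gamma^{-1}\xi',\eta],$$
so that $g_tu=\gamma z$ as in (4.3). Choose $s,s'$ so that $(u,g_su')$ and $(z,g_{s'}z')$ are stable pairs. Then $|s|\le d(u,u')$ and $|s'|\le2\varepsilon$, and $\gamma^{-1}g_t$ maps the first pair to the second. By (4.1) and Lemma 1,
$$d(z,z')\le3\,d(z,g_{s'}z')\le\frac{18T}{t}\,d(u,g_su')\le\frac{36T}{t}\,d(u,u').$$
This proves the claim.

Now put
$$d_A(\xi,\xi')=\sup_{\gamma\in\mathcal C\cup\{1\}}d_A^0(\gamma^{-1}\xi,\gamma^{-1}\xi').$$
Then $d_A^0\le d_A\le Cd_A^0$. Define $d_B$ on $B_0$ symmetrically. For $\gamma\in\mathcal C$, in these metrics,
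$$\operatorname{Lip}(\gamma^{-1}|_{A_0}),\ \operatorname{Lip}(\gamma|_{B_0})\le\min(1,C/|\gamma|).\tag{4.4}$$
Let $A_\delta,B_\delta$ be the open $\delta$-balls about $v^-,v^+$. For small $\delta$ they are open in $\partial Y$.

### The rectangle

**Proposition 5.** *There are open neighbourhoods $A\subset A_0$ of $v^-$ and $B\subset B_0$ of $v^+$ such that every return $\gamma$ of $A\times B$ lies in $\mathcal C$ and satisfies $\gamma B\subset B$ and $\gamma^{-1}A\subset A$.*

*Proof.* **Step 1.** *For small $\delta$, every return of $A_{3\delta}\times B_{3\delta}$ lies in $\mathcal C$, and either fixes $v^\pm$ or has both Lipschitz constants in (4.4) at most $1/10$.*

Otherwise there are counterexamples $\gamma_n$ with $g_{t_n}w_n=\gamma_nw_n'$ and $w_n,w_n'\to v$. If $t_n$ has a bounded subsequence, then $\gamma_n$ is constant along a further subsequence and translates $v$ forwards. It is then a positive power of $\gamma_v$, which is not a counterexample.

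If $t_n\to\infty$, apply Lemma 2 to $z_n=\gamma_n[w_n'^-,\eta_n]$ with arbitrary $\eta_n\in B_0$. This shows that $\gamma_nB_0\to v^+$ uniformly. Symmetrically $\gamma_n^{-1}A_0\to v^-$. So $\gamma_n\in\mathcal C$ for large $n$, and (4.4) gives a contradiction. Fix such a $\delta$.

**Step 2.** *Let $\xi\in\partial Y$, and let $1=\gamma_0,\gamma_1,\dots,\gamma_n$ be distinct elements of $\Gamma$ with*
$$\gamma_i^{-1}\xi\in A_{3\delta},\qquad b_\xi(\gamma_io,o)\ge0\qquad(0\le i\le n),$$
*and $\gamma_{i-1}B_\delta\cap\gamma_iB_\delta\ne\emptyset$ for $1\le i\le n$. Then $\gamma_iB_\delta\subset B_{2\delta}$ for all $i$.*

We use induction on $n$, for all $\xi$ at once. The case $n=0$ is trivial. Choose $j\ge1$ minimizing $b_\xi(\gamma_jo,o)$. The two shorter chains $(\gamma_j^{-1}\gamma_i)$, with $i=j,\dots,n$ and with $i=j,\dots,1$, satisfy the hypotheses for $\gamma_j^{-1}\xi$. Hence $\gamma_iB_\delta\subset\gamma_jB_{2\delta}$ for all $i\ge1$.

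Pick $\eta\in B_\delta\cap\gamma_1B_\delta$. Both $(\xi,\eta)$ and $\gamma_j^{-1}(\xi,\eta)$ lie in $A_{3\delta}\times B_{3\delta}$. Since $\gamma_j\neq1$ and $b_\xi(\gamma_jo,o)\ge0$, (4.2) shows that $\gamma_j$ is a return of this product.

If $\gamma_j$ fixes $v^+$, then $\gamma_jB_{2\delta}\subset B_{2\delta}$ by (4.4). Otherwise $\gamma_jB_{2\delta}$ has diameter at most $0.4\,\delta$ and contains $\eta\in B_\delta$, so the same inclusion holds. This completes the induction.

**Step 3.** Consider the monoid
$$\mathcal M=\{\gamma\in\mathcal C\cup\{1\}:\ \gamma B_{3\delta}\subset B_{3\delta},\ \gamma^{-1}A_{3\delta}\subset A_{3\delta}\}.$$
By Step 1 and the same diameter argument, it contains every return of $A_{2\delta}\times B_{2\delta}$.

Join $\gamma,\gamma'\in\mathcal M$ by an edge when $\gamma B_\delta\cap\gamma'B_\delta\ne\emptyset$. Let $\mathcal K$ be the connected component of $1$, and put $B=\bigcup_{\gamma\in\mathcal K}\gamma B_\delta$. By (4.2) and (4.3), Step 2 applies with $\xi=v^-$ to every simple path starting at $1$. So $B_\delta\subset B\subset B_{2\delta}$.

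Suppose $\gamma\in\mathcal M$ and $\gamma B\cap B\ne\emptyset$. Then the connected set $\gamma\mathcal K\subset\mathcal M$ meets or is adjacent to $\mathcal K$. So $\gamma\mathcal K\subset\mathcal K$, and $\gamma B\subset B$.

Construct $A$ symmetrically from the sets $\gamma^{-1}A_\delta$. A return $\gamma$ of $A\times B$ lies in $\mathcal M$, and $\gamma B\cap B$ and $\gamma^{-1}A\cap A$ are nonempty. The proposition follows. ∎

## 5. Coding

### First returns

Let $R=[A,B]$, and let $\mathcal R$ be the set of returns of $A\times B$. By Proposition 5 and (4.3), $\mathcal R$ is a semigroup. Moreover, for $w\in R$ and $\gamma\in\mathcal R$, the forward orbit of $w$ meets $\gamma R$ if and only if $w^+\in\gamma B$.

Call the elements of $\mathcal A=\mathcal R\setminus\mathcal R\mathcal R$ **letters**. Suppose the forward orbit of $w\in R$ meets $\gamma R$. If it meets $\gamma'R$ at an earlier positive time, then $\gamma=\gamma'(\gamma'^{-1}\gamma)\in\mathcal R\mathcal R$. Conversely, if $\gamma=\gamma'\gamma''\in\mathcal R\mathcal R$, then it meets $\gamma'R$ before $\gamma R$. So the letters are exactly the first returns. Each $\gamma\in\mathcal R$ is a unique product of letters, read off from any orbit starting in $[A,\gamma B]$.

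A product of $n$ letters has $|\gamma|\ge0.99\,n\iota-2\varepsilon$. By (4.4) and submultiplicativity, its Lipschitz constants are at most $C\theta^n$. For $x\in\Sigma=\mathcal A^{\mathbb Z}$, define $p(x)=[\xi,\eta]$ by
$$\{\eta\}=\bigcap_nx_0\cdots x_n\overline B,\qquad\{\xi\}=\bigcap_nx_{-1}^{-1}\cdots x_{-n}^{-1}\overline A .$$
With $\sigma$ the shift, (4.2) and (4.3) give
$$g_{\tau(x)}p(x)=x_0\,p(\sigma x),\qquad\big|\tau(x)-|x_0|\big|\le2\varepsilon .$$
If the orbit of $w\in R$ meets $\Gamma R$ infinitely often in both directions, its itinerary $x$ satisfies $p(x)=w$.

Suppose $x_i=y_i$ for $|i|\le n$. Then $d(p(x),p(y))$ and $d(p(\sigma x),p(\sigma y))$ are at most $C\theta^n$. Since $\tau(x)$ is the distance from $p(x)(0)$ to $x_0p(\sigma x)(0)$, convexity gives
$$|\tau(x)-\tau(y)|\le C\theta^n,\qquad d(g_tp(x),g_tp(y))\le C\theta^n\quad(0\le t\le\tau(x)).\tag{5.1}$$

For continuous $\psi$, put $\hat\psi(x)=\int_0^{\tau(x)}\psi(g_tp(x))\,dt$. Call $\psi$ **admissible** if, for each rectangle constructed as above, there are $C,\theta$ with
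$$|\hat\psi(x)-\hat\psi(y)|\le C\theta^n\Big(1+\sum_{|i|\le n}|x_i|\Big)^3\quad\text{whenever }x_i=y_i\text{ for }|i|\le n.\tag{5.2}$$
Admissible functions form a vector space. By (5.1), it contains the Hölder functions. We prove Theorem A for all admissible $\varphi$ and $\psi$.

### Closed geodesics

For $\gamma\in\mathcal R$, let $w_\gamma$ be the image under $p$ of the periodic repetition of the word $\gamma$. It is an axis of $\gamma$ and defines a regular closed geodesic. Write $\ell(\gamma)$ and $\psi(\gamma)$ for its length and its $\psi$-integral.

The pair $(w_\gamma,\ell(\gamma))$ determines $\gamma$, and visits to $\Gamma S$ are at least $0.99\,\iota$ apart. So a closed geodesic of length $\ell$ arises from at most $C\ell$ elements $\gamma$. By Lemma 4(b), for continuous $\varphi$,
$$\sum_{\gamma\in\mathcal R}e^{\varphi(\gamma)-s\ell(\gamma)}<\infty\qquad(s>P(\varphi)).\tag{5.3}$$

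Every $w\in R$ is a limit of points $w_\gamma$. Indeed, Lemma 3 and small time shifts give $g_{t_n}w_n=\gamma_nw_n'$ with $w_n,w_n'\in R$ tending to $w$ and $t_n\to\infty$. The set $\gamma_n^{-1}A_0\times\gamma_nB_0$ contains $(w_n'^-,w_n^+)$ and the endpoint pair of $w_{\gamma_n}$. Its diameter tends to $0$ by (4.4).

### Blocks

Fix $K>0$, and call a letter $a$ *long* if $|a|>K$. An integer $n$ is a **cut** of $x\in\Sigma$ if
$$|x_{n+k-1}|\le Kk\quad\text{and}\quad|x_{n-k}|\le Kk\qquad\text{for all }k\ge1.$$
A letter that violates one of these inequalities *obstructs* $n$. Only long letters obstruct, and an occurrence of $a$ obstructs at most $2|a|/K$ integers.

A nonempty word $a_1\dots a_m$ is *tame* if $|a_i|\le K\min(i,m+1-i)$ for all $i$. A **block** is a tame word that is not a concatenation of two tame words.

The word between two cuts is tame, and a splitting of it into two tame words gives a further cut. Also, every junction in a bi-infinite concatenation of tame words is a cut. So concatenation identifies the full shift $\Omega=\{\text{blocks}\}^{\mathbb Z}$ with the set of $x\in\Sigma$ that have a cut at $0$ and infinitely many cuts in both directions. The shift on $\Omega$ is the first return map of $\sigma$ to this set.

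For $\omega\in\Omega$, let $r(\omega)$, $\Phi(\omega)$ and $\Psi(\omega)$ be the Birkhoff sums of $\tau$, $\hat\varphi$ and $\hat\psi$ over the letters of $\omega_0$. A function $F$ on $\Omega$ is *locally Hölder* if $|F(\omega)-F(\omega')|\le C\theta^n$ whenever $n\ge0$ and $\omega_j=\omega'_j$ for $|j|\le n$.

**Lemma 6.** *If $\psi$ is admissible, then $\Psi$ is locally Hölder. In particular, so is $r$.*

*Proof.* Let $\omega_j=\omega_j'$ for $|j|\le n$. Consider the $i$-th of the $m$ letters of $\omega_0$, and put $k=\min(i,m+1-i)$. The two letter sequences agree within distance $n+k-1$ of this position. By the cut condition at the nearer end of $\omega_0$, each letter in that range has size at most $2K(n+k)$. Each value of $k$ occurs at most twice, so (5.2) gives
$$|\Psi(\omega)-\Psi(\omega')|\le C\sum_{k\ge1}(n+k)^6\theta^{n+k}.$$
This is exponentially small in $n$. ∎

Consequently, if $W$ is a word of $n$ blocks, the $n$-th Birkhoff sums of $r$ and $\Psi$ on the cylinder $[W]$ equal $\ell(W)$ and $\psi(W)$ up to uniformly bounded errors.

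### Lifting measures

Let $O\subset GX$ be the image of the open set $\{g_sw:w\in R,\ |s|<1\}$. For $M>0$, define the closed set
$$E_M=\{u\in GX:\ g_tu\notin O\text{ for }0\le t\le M\}.$$

**Lemma 7.** *Let $K\ge10(M+3)$.*

*(a) The closed geodesic of a block $W$ spends time at least $\ell(W)/4-K$ in $E_M$.*

*(b) Let $\mu$ be ergodic with $\mu(E_M)<1/4$. There is an invariant probability $\nu$ on $\Omega$, with $\int r\,d\nu<\infty$, such that $(\omega,t)\mapsto g_tp(\omega)$ is an isomorphism from the normalized suspension of $\nu$ to $\mu$.*

*Proof.* Let $x_0=a$ be long. The point $p(x)$ is a limit of points of $[A,aB]$, whose first return time is at least $|a|-2\varepsilon$. Since $E_M$ is closed, $g_tp(x)$ projects into $E_M$ for $1\le t\le|a|-M-2$. So a long letter $a$ contributes time at least $0.9|a|$ in $E_M$. Note also that $\tau(x)\le1.01|x_0|$ for all $x$.

(a) Let $W=a_1\dots a_m$, and let $\Lambda$ be the total size of its long letters. Each of the $m-1$ inner junctions is obstructed by a letter of $W$, since otherwise both parts would be tame. Thus $(m-1)K\le2\Lambda$, and
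$$\ell(W)\le1.01(mK+\Lambda)\le1.01(K+3\Lambda).$$
Hence $0.9\Lambda\ge\ell(W)/4-K$.

(b) We have $\mu(O)>0$, since otherwise $\mu(E_M)=1$. So almost every orbit crosses the image of $R$ infinitely often in both directions. The itinerary map is Borel and has left inverse $p$. It therefore represents $\mu$ as the suspension under $\tau$ of an ergodic probability $\nu_\Sigma$ on $\Sigma$, with $\int\tau\,d\nu_\Sigma<\infty$.

Put $\Lambda=\int_{\{|x_0|>K\}}|x_0|\,d\nu_\Sigma$. If $0$ is almost surely not a cut, then shift invariance gives
$$1\le\sum_i\nu_\Sigma(x_i\text{ obstructs }0)=\int\#\{n:x_0\text{ obstructs }n\}\,d\nu_\Sigma\le2\Lambda/K.$$
Then $\int|x_0|\,d\nu_\Sigma\le K+\Lambda\le3\Lambda$, so $\mu(E_M)\ge0.9/3.03>1/4$. This contradicts the hypothesis. Hence $\nu_\Sigma(\Omega)>0$ by Poincaré recurrence, and we take $\nu$ to be the normalized restriction of $\nu_\Sigma$ to $\Omega$. ∎

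## 6. Proof of Theorem A

We use the standard theory of countable full shifts. For locally Hölder $F$ on $\Omega$, with Birkhoff sums $F_n$, put
$$P_\Omega(F)=\lim_n\frac1n\log\sum_{\sigma^n\omega=\omega}e^{F_n(\omega)}.$$

**(S1)** $P_\Omega(F)$ is the supremum of the pressures on finite subalphabets. If it is finite, there is an ergodic Gibbs probability $\nu_F$, satisfying
$$\nu_F[\omega_0\dots\omega_{n-1}]\asymp e^{F_n(\omega)-nP_\Omega(F)}.$$
Every invariant probability $\nu$ with $F\in L^1(\nu)$ then satisfies $h(\nu)+\int F\,d\nu\le P_\Omega(F)$, with equality only if $\nu=\nu_F$. See [S, BS, MU].

**(S2)** Let $G:\Omega\to\mathbb R^k$ be locally Hölder, with $\int e^{c|G|}d\nu_F<\infty$ for some $c>0$. Then $s\mapsto P_\Omega(F+s\cdot G)$ is analytic near $0$, with gradient $\int G\,d\nu_F$ at $0$. If $k=1$, then $G$ satisfies the central limit theorem, with variance the second derivative at $0$. The variance vanishes exactly when $G-\int G\,d\nu_F$ sums to zero on every periodic orbit. These are the usual consequences of the spectral gap of the transfer operator [AD, MU, S].

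The reduction from two-sided to one-sided shifts is given in [PSZ, §3].

### Step 1: lifted equilibrium states are Gibbs

Let $\mu$ be an ergodic equilibrium state of an admissible $\varphi$. Suppose $\mu(E_M)<1/4$ and $K\ge10(M+3)$. Let $\nu$ be the lift from Lemma 7, and put $P=P(\varphi)$ and $F=\Phi-Pr$.

On a finite subalphabet, (5.3) shows that $\Phi-sr$ has nonpositive pressure for every $s>P$. Letting $s\downarrow P$ and using (S1) gives $P_\Omega(F)\le0$. Abramov's formula gives $h(\nu)+\int F\,d\nu=0$. By (S1),
$$P_\Omega(\Phi-Pr)=0,\qquad\nu=\nu_F,\qquad\nu[W]\asymp e^{\varphi(W)-P\ell(W)}\tag{6.1}$$
for all finite words $W$ of blocks.

### Step 2: uniqueness and support

By Lemma 4(a), ergodic equilibrium states exist. Let $\mu$ be one. The pressure gap gives $\mu(\mathrm{Reg})=1$. Build the rectangle at a regular $v$ that projects into $\operatorname{supp}\mu$. Then $\mu(O)>0$, so $\mu(E_M)\to0$ as $M\to\infty$ by ergodicity. Thus Step 1 applies for all large $K$.

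Gibbs measures have full support and $p$ is continuous. So $\operatorname{supp}\mu$ contains the image of $p(\Omega)$ for all large $K$. Each $w_\gamma$ lies in $p(\Omega)$ once $K$ exceeds the sizes of its letters. These points approximate every point of $R$, so $O\subset\operatorname{supp}\mu$. Lemma 3 now gives $\operatorname{supp}\mu=\overline{\mathrm{Reg}}$.

Therefore any two ergodic equilibrium states charge the same set $O$. Step 1 applies to both with common $M$ and $K$, so they coincide. Ergodic decomposition completes the proof of (1).

From now on, fix a rectangle at any regular $v$, a number $M$ with $\mu(E_M)<1/4$, and any $K\ge10(M+3)$.

### Step 3: exponential tails

Let $\mathcal G_n$ consist of the closed geodesics of single blocks with length in $(n-1,n]$. Suppose
$$\limsup_n\frac1n\log\sum_{c\in\mathcal G_n}e^{\varphi(c)}=P.$$
By Lemma 4(b) and uniqueness, the weighted averages of the $\mu_c$ converge to $\mu$ along a subsequence. Since $E_M$ is closed, Lemma 7(a) gives $\mu(E_M)\ge1/4$, a contradiction.

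So the limit superior is less than $P$. Each $c\in\mathcal G_n$ comes from at most $Cn$ blocks. By (6.1), $\nu\{r>n\}$ decays exponentially. This proves (2).

### Step 4: equidistribution

We claim that there are $L,c_0>0$ such that, for all large $t$,
$$\sum_{t-L<\ell(W)\le t}\nu[W]\ge c_0,\tag{6.2}$$
where $W$ ranges over finite words of blocks.

Choose $N$ so that the set $H$ of points of the suspension that reach the base within time $N$ has measure at least $3/4$. Then $H\cap g_{-t}H$ has measure at least $1/2$. Each of its points has the form $g_{-u}(\omega,0)$, where $0\le u\le N$ and $|r_n(\omega)-t|\le N$ for some $n$. The set of such $\omega$ therefore has measure at least $\int r\,d\nu/(2N)$. Bounded distortion and a bounded change of $t$ give (6.2).

By (6.1), (6.2) and the multiplicity bound, the sum of $e^{\varphi(c)}$ over regular closed geodesics with $t-L<\ell(c)\le t$ is at least $e^{Pt}/(Ct)$. This persists for larger $L$. Lemma 4(b) and uniqueness give (3).

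### Step 5: analyticity and the central limit theorem

For small $|s|$, the potential $\varphi+s\psi$ has a pressure gap, and hence a unique equilibrium state $\mu_s$. By Lemma 4(a) and uniqueness, $\mu_s\to\mu$ as $s\to0$. Since $E_M$ is closed, $\mu_s(E_M)<1/4$ for small $|s|$.

Step 1 therefore applies to $\mu_s$ on the same shift $\Omega$, and gives
$$Q(s,P_s)=0,\qquad\text{where }Q(s,q)=P_\Omega(\Phi+s\Psi-qr).$$
We have $|\Psi|\le\|\psi\|_\infty r$. By Step 3 and (S2), $Q$ is analytic near $(0,P)$, and $\partial_qQ(0,P)=-\int r\,d\nu\ne0$. As $P_s$ is continuous, the implicit function theorem proves (4).

For (5), we may assume that $\int\psi\,d\mu=0$. Then $\int\Psi\,d\nu=0$, so $P_0'=0$ and
$$P_0''=\partial_s^2Q(0,P)\Big/\int r\,d\nu .$$
By (S2), both $\Psi$ and $r$ satisfy the central limit theorem. For a bounded mean-zero observable and a roof with all moments, this implies the central limit theorem for the suspension, with the variance of $\Psi$ divided by $\int r\,d\nu$ [MT, Theorem 1.1]. That variance is $P_0''$.

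By (S2), it vanishes exactly when $\psi$ integrates to zero on all closed geodesics coded by periodic points of $\Omega$. These are all regular. Conversely, any given regular closed geodesic is coded in this way if we choose $v$ on it and take $K$ large. Since $P_0''$ does not depend on these choices, (5) follows.

### Step 6: large deviations

Fix a small $s$, and let $\nu_s$ be the lift of $\mu_s$. By (6.1),
$$\nu[W]\,e^{s\psi(W)}\asymp\nu_s[W]\,e^{(P_s-P)\ell(W)}.\tag{6.3}$$
Since $|P_s-P|\le|s|\|\psi\|_\infty$, we have $\int e^{cr/2}d\nu_s<\infty$ for small $|s|$, with $c$ as in (2).

*Lower bound.* Consider the words $W$ in (6.2), applied to $\nu_s$. Their cylinders have bounded overlap, and $\psi_t=\psi(W)+O(1)$ on $[W]\times[0,\iota/2]$. So (6.3) gives
$$\int e^{s\psi_t}d\mu\ge C^{-1}e^{t(P_s-P)}.$$

*Upper bound.* Let $W=W_1\dots W_n$ be the blocks met by an orbit segment of length $t\ge1$. Then $n\le Ct$. With $e(W)=\ell(W_1)+\ell(W_n)$,
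$$|\ell(W)-t|\le e(W)+C,\qquad|\psi(W)-\psi_t|\le\|\psi\|_\infty e(W)+C.$$
The starting points with a given word $W$ have measure at most $C\ell(W_1)\nu[W]$. By (6.3) and Cauchy–Schwarz, for small $|s|$,
$$\int e^{s\psi_t}d\mu\le Ce^{t(P_s-P)}\sum_{n\le Ct}\int r\,e^{2|s|\|\psi\|_\infty(r+r\circ\sigma^{n-1})}d\nu_s\le Ct\,e^{t(P_s-P)}.$$

This proves the first assertion of (6). The second follows by the local Gärtner–Ellis theorem [PS], since $P_s$ is analytic and strictly convex near $0$. ∎

## 7. Proof of Theorem B

The argument is related to growth gap arguments for groups with contracting elements [Y].

Assume $\mathrm{Sing}\ne\emptyset$, and fix a rectangle. The level sets of $\varphi$ divide $\mathrm{Sing}$ into finitely many compact invariant sets. Let $Z$ be one of maximal pressure. After subtracting a constant, $\varphi=0$ on an open set $N\supset Z$, and $P(\mathrm{Sing},\varphi)=h:=h_{\rm top}(Z)$. Shrink $N$ so that it misses the image of $[A_0,B_0]$.

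Let $D=\operatorname{diam}X$. Let $\Gamma_n$ be the set of $\gamma$ for which some lift $z$ of a point of $Z$ satisfies $d(z(0),o)\le D$ and $d(z(n),\gamma o)\le D$. Then $\Gamma_{n+m}\subset\Gamma_n\Gamma_m$.

The pairs $(z,\gamma^{-1}g_nz)$ range over a fixed compact set. So by convexity, an $(n,\delta)$-separated subset of $Z$ has at most $C_\delta\,\#\Gamma_n$ elements. Fekete's lemma gives
$$\#\Gamma_n\ge e^{nh}\quad\text{for all }n.\tag{7.1}$$

A geodesic parallel to a lift of a point of $Z$ also projects into $Z$. Indeed, the geodesics in the strip between them form a connected set of singular geodesics. By compactness and convexity, we obtain:

$(*)$ For each finite $\Delta\subset\Gamma$ there is $C$ with the following property. If $\gamma'\in\Delta\Gamma_n\Delta$, and $u\in GY$ and $\ell>0$ satisfy $d(u(0),o)\le1$ and $d(u(\ell),\gamma'o)\le1$, then $|\ell-n|\le C$ and $g_tu$ projects into $N$ for $C\le t\le\ell-C$.

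By Lemma 3 and small time shifts, there is a finite $\Delta$ such that, for $n\ge n_0$ and $\gamma\in\Gamma_n$, some $\gamma'\in\Delta\gamma\Delta$ lies in $\mathcal R$. Apply $(*)$ to $w_{\gamma'}$. All junctions between its letters occur within bounded time of the two ends. So, after increasing $n_0$, one letter $a$ of $\gamma'$ lies in $\Delta'\gamma\Delta'$, for a fixed finite set $\Delta'$.

The assignment $(n,\gamma)\mapsto a$ is boundedly many-to-one. By $(*)$ for $\Delta'$, we have $|\hat\varphi(x)|\le C$ and $|\tau(x)-n|\le C$ whenever $x_0=a$. Thus, by (7.1), for $h<s\le h+1$,
$$\sum_{a\in\mathcal A}\ \inf_{x_0=a}e^{\hat\varphi(x)-s\tau(x)}\ \ge\ C^{-1}\sum_{n\ge n_0}e^{n(h-s)},$$
with $C$ independent of $s$.

For $s$ close to $h$, the right side exceeds $1$. Since $\mathcal R$ is free on $\mathcal A$, the series (5.3) then diverges. Hence $P(\varphi)\ge s>h$. ∎

## 8. Examples and the geometric potential

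**Proposition 8.** *(a) A geodesic through a point with a CAT(−k) neighbourhood, $k>0$, is regular.*

*(b) In a piecewise Euclidean complex, a geodesic through a vertex is regular if its two directions there are at distance greater than $\pi$ in the link.*

*(c) In a Riemannian manifold, a geodesic is regular if and only if it has no nonzero parallel normal Jacobi field.*

*Proof.* For a stable pair, put $f(t)=d(u(t),w(\mathbb R))$ and $\rho(t)=d(u(t),w(t))$. Then $f$ is convex and nonincreasing. Also $f\le\rho\le2f$, because Busemann functions are $1$-Lipschitz.

Suppose that $f(0)\le\kappa f(-t_0)$ for all stable pairs near $v$, with fixed $\kappa<1$ and $t_0>0$. Convexity then gives $f(-T)\ge4f(0)$ for a fixed $T$, and so $\rho(-T)\ge2\rho(0)$. Unstable pairs are symmetric. In (a) and (b), we check this criterion with $v(0)$ the given point.

(a) Rescale so that $k=1$, and take $t_0$ small. Let $y_\pm$ be the points of $w(\mathbb R)$ nearest to $x_\pm=u(\pm t_0)$. Comparing the triangles $x_-x_+y_+$ and $x_-y_+y_-$ with $\mathbb H^2$ gives
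$$f(0)\le(1+o(1))\,\frac{f(-t_0)+f(t_0)}{2\cosh t_0}\qquad\text{as }u,w\to v .$$
Since $f(t_0)\le f(-t_0)$, the criterion holds.

(b) Near the vertex, the space is a Euclidean cone over the link. So all geodesics near $v$ pass through the vertex. Hence $f(1)=0$, and $f(0)\le f(-1)/2$.

(c) Horospheres are $C^2$ [HI], so stable Jacobi fields are variation fields of stable pairs. Along a regular geodesic they satisfy $|J(-T)|\ge2|J(0)|$. This excludes nonzero parallel normal fields.

Conversely, suppose $v$ is not regular. After reversing time if necessary, there are stable pairs $u_n,w_n\to v$ with $\rho_n(-n)<2\rho_n(0)$. Their differences, divided by $\rho_n(0)$, subconverge to a Jacobi field along $v$ of norm at most $2$. Its normal part is nonzero, because $f_n(0)\ge\rho_n(0)/2$. Bounded Jacobi fields are parallel. ∎

For example, take the Salvetti complex of the right-angled Artin group of the pentagon. It has rank one [BC] and is geodesically complete. Its vertex link has two points at distance $5\pi/4$, so $\mathrm{Reg}\ne\emptyset$ and Theorems A and B apply. Here $Y$ contains the product of a branching tree and a line, and $\mathrm{Sing}$ has positive entropy.

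**Proof of Corollary D.** We take $\varphi^u=-\operatorname{tr}\mathcal U$, where $\mathcal U$ is the second fundamental form of the unstable horosphere. This function is continuous and has the same integrals against invariant measures as the usual geometric potential [BCFT]. We show that it is admissible.

Let $x_i=y_i$ for $|i|\le2n$. Put $N=1+\sum_{|i|\le2n}|x_i|$ and $t_-=\sum_{i=1}^n\tau(\sigma^{-i}x)$. As in (5.1), the orbits of $p(x)$ and $p(y)$ are $C\theta^n$-close during $[-t_-,\tau(x)]$.

Choose parallel normal frames along them that are $C\theta^n$-close at time $0$. Holonomy is bounded by a constant times the enclosed area, so the frames stay $CN\theta^n$-close on this interval. The curvature matrices in the two Jacobi equations therefore satisfy $\|\mathsf R_1-\mathsf R_2\|\le CN\theta^n$.

Fix $t_0\in[0,\tau(x)]$. Let $J_1,J_2$ be the unstable Jacobi matrices with $J_i(t_0)=I$. Then $\|J_i(t)\|\le1$ for $t\le t_0$. By regularity, unstable Jacobi fields double within time $T$ of each visit to $\Gamma S$. Hence $\|J_1(-t_-)\|\le C\theta^n$.

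Integrate the Wronskian identity
$$\big(J_1^{\top}(\mathcal U_1-\mathcal U_2)J_2\big)'=J_1^{\top}(\mathsf R_2-\mathsf R_1)J_2$$
over $[-t_-,t_0]$. This gives $\|\mathcal U_1(t_0)-\mathcal U_2(t_0)\|\le CN^2\theta^n$. Integrating over $t_0$ and using (5.1) gives (5.2). So Section 6 applies.

On a rank one surface, $q\varphi^u$ has a pressure gap for every $q<1$ [BCFT, proof of Theorem C]. Theorem A(4), with $\psi=\varphi^u$, gives analyticity at each such $q$. ∎
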